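\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\I}{\mathcal I}
\newcommand{\Par}{\mathcal P}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\pp}{\mathfrak p}
\newcommand{\Db}{\overline D}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\id}{id}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{mr}{Main Result}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Minimal spines for $S$-arithmetic groups}
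\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected semisimple group of any rank over a number field $k$, and let $\Gamma$ be an $S$-arithmetic subgroup, possibly with torsion. We retract the product of the symmetric space and the Bruhat--Tits buildings, $\Gamma$-equivariantly, onto a cocompact set of dimension $\vcd(\Gamma)$. This spine is minimal: no proper invariant subset of it is contractible. Its pieces are indexed by finite sets of parabolic subgroups. The spines for all $S$ and all $\Gamma$ come from one continuous $G(k)$-equivariant family of minimal spines in the symmetric space, parameterized by the adelic building. We also prove that the spines of an arithmetic group form a contractible space.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a connected semisimple group over a number field $k$, let $q$ be its $k$-rank, and let $D$ be the symmetric space of $G(k\otimes\R)$. Fix a finite set $S$ of finite places, possibly empty, and let $B_S$ be the product of the Bruhat--Tits buildings at these places. An $S$-arithmetic subgroup $\Gamma\subset G(k)$ acts properly on the contractible space $X=D\times B_S$, so its cohomology can be computed from $X$. If $q>0$, this space is larger than necessary. The quotient is not compact, and by Borel and Serre \cite{BS,BS2} the virtual cohomological dimension of $\Gamma$ is only $\dim X-q$. A \emph{spine} is a $\Gamma$-equivariant deformation retract of $X$ that has compact quotient and dimension $\vcd(\Gamma)$.

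The classical constructions concern $S=\emptyset$. Soul\'e \cite{Sou} treats $\SL_3(\Z)$, Ash \cite{A,A2} the linear symmetric spaces, and MacPherson and McConnell \cite{MM} the group $\Sp_4(\Z)$. Yasaki \cite{Y} treats all groups of $\Q$-rank 1. His spine is a union of semi-analytic pieces indexed by sets of parabolic subgroups, and it moves in a family with one parameter fewer than the number of cusps. For general lattices, Aramayona, Degrijse, Mart\'inez-P\'erez and Souto \cite{ADMS} and Lacoste \cite{L1} show that $D$ is equivariantly homotopy equivalent to a complex of dimension $\vcd(\Gamma)$, but their complexes are not subsets of $D$.

Two finer properties are known for the well-rounded retract of \cite{A2}. Pettet and Souto \cite{PS} prove that for $\SL_n(\Z)$ it is \emph{minimal}: it has no proper closed invariant contractible subset. McConnell and MacPherson \cite{McM} join it to its Hecke translates by one-parameter families of spines, and use these to compute Hecke operators for $\GL_n$. Galt and McConnell \cite{GM} adapt that algorithm to $\Sp_4$.

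In this paper we obtain minimal spines, and Hecke-equivariant families of them, for every semisimple group. This extends the main theorem of \cite{Y} to all ranks and to all $S$.

\begin{mr}
Let $G$ be a connected semisimple group over a number field $k$, and let $\Gamma\subset G(k)$ be an $S$-arithmetic subgroup. There is a $\Gamma$-equivariant strong deformation retraction of $X=D\times B_S$ onto a closed set $X_0$ with the following properties:
\begin{enumerate}
\item $X_0$ is locally semi-algebraic, $\Gamma\backslash X_0$ is compact, and $\dim X_0=\vcd(\Gamma)$.
\item If $\Lambda\subset\Gamma$ has finite index, every $\Lambda$-equivariant map from a contractible $\Lambda$-space to $X_0$ is onto. In particular, no proper $\Lambda$-invariant subset of $X_0$ is contractible.
\item For each $b\in B_S$, the slice $Z_b=\{z\in D\mid (z,b)\in X_0\}$ is a minimal spine for the stabilizer of $b$. It depends continuously on $b$ in the Hausdorff metric.
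\item There is a locally finite decomposition $X_0=\coprod X'(\I)$ into locally semi-algebraic sets, with $\gamma\cdot X'(\I)=X'({}^\gamma\I)$ for $\gamma\in\Gamma$. Here $\I$ ranges over finite sets of minimal parabolic $k$-subgroups that are unions of apartments. The pieces for which $\I$ is a single apartment have dense union.
\end{enumerate}
These retractions, for all $S$ and all $\Gamma$, are restrictions of one $G(k)$-equivariant deformation retraction of $D\times B$, where $B$ is the adelic building. When $S=\emptyset$, the space of all locally semi-algebraic spines for $\Gamma$ is contractible in the Hausdorff metric, and so is the subspace of minimal ones.
\end{mr}

For $q=1$ and $S=\emptyset$ we recover Yasaki's spine and its decomposition. For $q\geq2$ the construction involves choices and does not give explicit inequalities. The retraction preserves $D\times\sigma$ for every simplex $\sigma$ of $B$. We do not show that it can be made to preserve every fiber $D\times\{b\}$, as the retraction of \cite{McM} does for $\GL_n$.

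A first spine for an arithmetic group comes from Wall's handle trading \cite{W}. Torsion is dealt with by comparing fixed sets with $\vcd(\Gamma)$, as in \cite{ADMS,L1}. We then alter this spine until every point lies in a closed top cell and every top cell is dual to an apartment. That such duality forces minimality is the idea of \cite{PS}. Finally, we assemble the spines of the vertex stabilizers over $B$. Abstractly this is the usual gluing of classifying spaces by mapping cylinders. The point is to carry it out inside $D\times B$, and minimality is what makes the resulting family continuous.

Sections~\ref{sec:background} and~\ref{sec:definitions} fix notation and give the main definitions. Section~\ref{sec:singular} studies the points with non-trivial stabilizer. Section~\ref{sec:compress} constructs a spine into which $D$ can be compressed, and Section~\ref{sec:minimal} makes it minimal. Section~\ref{sec:family} constructs the family and completes the proof. Section~\ref{sec:examples} gives examples.

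\section{Notation and background}\label{sec:background}

Put $n=\dim D$ and $d=n-q$. Let $\Par$ be the set of minimal parabolic $k$-subgroups. A $\Gamma$-invariant closed set is \emph{cocompact} if its quotient is compact.

\subsection{Borel--Serre compactification}
We recall the following from \cite{BS}. The space $D$ is the interior of a contractible manifold with corners $\Db$ on which $G(k)$ acts. Arithmetic subgroups act properly and cocompactly. The boundary $\partial\Db$ is homotopy equivalent to the Tits building, hence to a wedge of $(q-1)$-spheres.

The top reduced homology of the building is the Steinberg module $\St\subset\Z[\Par]$. It is generated by the \emph{apartment classes}, the fundamental cycles of apartments. We identify an apartment with its finite set of chambers in $\Par$. If $q=0$, then $\St=\Z$ and the apartment classes are $\pm1$. Poincar\'e duality gives
\begin{equation}\label{eq:duality}
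H^d_c(\Db)=\St,\qquad H^j_c(\Db)=0\quad(j\neq d),
\end{equation}
and the two actions of an element of $G(k)$ agree up to sign.

\subsection{The adelic building}\label{sec:building}
For each finite place $\pp$ choose a vertex $o_\pp$ of the building $B_\pp$, with stabilizer $G(\mathcal O_\pp)$ for almost all $\pp$ \cite[\S3.9]{T}. Let $B$ be the set of points of $\prod B_\pp$ with almost all coordinates equal to $o_\pp$. It is a polysimplicial complex on which $G(k)$ acts. We give it the weak topology and triangulate it by its barycentric subdivision. The vertices of each simplex $\sigma$ are then ordered in a $G(k)$-invariant way. The stabilizer $\Gamma_\sigma\subset G(k)$ is arithmetic and fixes $\sigma$ pointwise.

An $S$-arithmetic group $\Gamma$ is bounded at each $\pp\notin S$. It therefore fixes the barycenter of a cell of $B_\pp$, which can be taken to be $o_\pp$ for almost all $\pp$. These points identify $B_S$ with a $\Gamma$-invariant subcomplex of $B$. By \cite[\S6]{BS2}, $\Gamma$ is virtually torsion-free, it has finitely many orbits of simplices in $B_S$, their stabilizers in $\Gamma$ are arithmetic, and
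\begin{equation}\label{eq:vcd}
\vcd(\Gamma)=d+\dim B_S.
\end{equation}

\subsection{Tame sets}\label{sec:tame}
Let $\Gamma$ be arithmetic. As the set of Cartan involutions of a Lie algebra, $D$ is semi-algebraic, and $G(k)$ acts by semi-algebraic maps. The corner charts of $\Db$ come from Langlands decompositions, so they are semi-algebraic on $D$. By continuity, their transition maps and the action on $\Db$ are semi-algebraic.

Call a set \emph{tame} if it is locally semi-algebraic, and call a continuous map tame if its graph is. Piecewise linear (PL) maps are tame, and so are composites of tame maps. A tame equivariant map of $D$ takes cocompact tame sets to cocompact tame sets and does not raise their dimension.

Any finitely many closed invariant tame subsets of $\Db$, or of its product with a simplex, are subcomplexes of a tame $\Gamma$-invariant triangulation. Indeed, the quotient is a compact semi-algebraic set \cite[Ch.~10]{vdD}. One triangulates it compatibly with the given sets and the orbit types \cite[Ch.~8]{vdD}, lifts, and subdivides barycentrically. All our triangulations are of this kind, so stabilizers are constant on open simplices. By \cite{SY}, $D$ and its fixed sets are PL manifolds in any such triangulation.

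A $\Gamma$-space is \emph{$\Gamma$-contractible} if the fixed set of every finite subgroup is contractible. The space $D$ is an example. By the equivariant Whitehead theorem \cite{Lu}, an invariant closed subpolyhedron of a $\Gamma$-contractible proper $\Gamma$-polyhedron is an equivariant strong deformation retract if and only if it is $\Gamma$-contractible.

For a full invariant subcomplex $Y$, let $u_Y:\Db\to[0,1]$ be the simplicial function that is $1$ at the vertices of $Y$ and $0$ at the others. A point with $0<u_Y<1$ lies on a unique segment, inside a simplex, from $Y$ to $\{u_Y=0\}$. We call these the \emph{join segments} of $Y$. Stabilizers are constant on their interiors.

Suppose $\partial\Db$ is full, and put
\[
w=1-u_{\partial\Db},\qquad M_\eps=\{w\geq\eps\},\qquad E_\eps=D\sm M_\eps\qquad(0<\eps<1).
\]
Every cocompact subset of $D$ lies in some $M_\eps$. Sliding along join segments shows that the $M_\eps$ are $\Gamma$-contractible and equivariantly isotopic to one another, and that $E_\eps\simeq\partial\Db$. We write $M$ and $E$ when $\eps$ does not matter.

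\subsection{Handles}
We use the standard facts on collapses, regular neighborhoods and handles from \cite{RS}, and the following theorem.

\begin{thm}[\cite{W}; see also {\cite[Ch.~6]{RS}}]\label{thm:wall}
Let $W$ be a compact connected PL $n$-manifold whose boundary is the union of two $(n-1)$-manifolds $\partial_0W$ and $\partial_1W$ that meet in their common boundary. If $(W,\partial_0W)$ is $r$-connected and $r\leq n-4$, then $W$ has a handle decomposition on $\partial_0W$ with no handles of index at most $r$.
\end{thm}

The dual handles have index at most $n-r-1$. Collapsing them onto their cores shows that $W$ collapses to the union of $\partial_1W$ and a polyhedron of dimension at most $n-r-1$.

\section{Main definitions}\label{sec:definitions}

\begin{defn}
Let $\Gamma$ be $S$-arithmetic. An invariant set $Z\subset X$ is \emph{minimal} if, for every subgroup $\Lambda$ of finite index, every $\Lambda$-map from a contractible $\Lambda$-space to $Z$ is onto.
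\end{defn}

\begin{prop}\label{prop:criterion}
Let $Z\subset X$ be a cocompact $\Gamma$-equivariant retract. If $H^*_c(U)\to H^*_c(Z)$ is non-zero for every non-empty open $U\subset Z$, then $Z$ is minimal.
\end{prop}

\begin{proof}
Let $f:Y\to Z$ be a $\Lambda$-map with $Y$ contractible. We may assume that $\Lambda$ is torsion-free. Then $X$ is a free $\Lambda$-complex, so there is a $\Lambda$-map $X\to Y$. This gives a $\Lambda$-map $F:Z\to Z$ with image in $f(Y)$. The geodesic homotopy, followed by the retraction, is a $\Lambda$-homotopy from $F$ to the identity. It is proper because $Z$ is cocompact. Hence $F(Z)$ is closed and $F^*$ is the identity on $H^*_c(Z)$. But $F^*$ kills the image of $H^*_c(Z\sm F(Z))$. So $F(Z)=Z$.
\end{proof}

From here until Section~\ref{sec:family}, $\Gamma$ is arithmetic. By restriction of scalars we take $k=\Q$.

\begin{defn}
A \emph{spine} for $\Gamma$ is a cocompact, tame, $\Gamma$-contractible subset of $D$ of dimension $d$.
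\end{defn}

Let $Z\subset D$ be any cocompact contractible tame set. Passing to a torsion-free subgroup of finite index shows that $Z\subset\Db$ is a proper homotopy equivalence. So \eqref{eq:duality} holds for $Z$, and in particular $\dim Z\geq d$. An equivariant homotopy of $Z$ in $\Db$ is proper, so it respects the identification $H^d_c(Z)=\St$.

An open subset $U\cong\R^d$ of $Z$ has a \emph{class} $c(U)\in\St$, defined up to sign as the image of a generator of $H^d_c(U)$. A smaller open cell in $U$ has the same class. The next definition is therefore independent of the triangulation.

\begin{defn}\label{defn:taut}
A spine $Z$ is \emph{taut} if it is the union of its closed $d$-simplices and the class of each open $d$-simplex is an apartment class. The \emph{label} $\I(z)\subset\Par$ of $z\in Z$ is then the union of the apartments belonging to the $d$-simplices that contain $z$.
\end{defn}

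By Proposition~\ref{prop:criterion}, a taut spine is minimal.

\begin{defn}
A \emph{pseudo-isotopy} of a manifold is a tame homotopy $g_t$, $0\leq t\leq1$, such that $g_0=\id$ and $g_t$ is a homeomorphism for $t<1$. Pseudo-isotopies and isotopies of $D$ are understood to be tame and $\Gamma$-equivariant. A \emph{compression} into $Z$ is a pseudo-isotopy $h$ of $D$ with $h_1(D)\subset Z$.
\end{defn}

If $h$ is a compression into $Z$ and $g$ is a pseudo-isotopy, then $g_t\circ h_t$ is a compression into $g_1(Z)$. There is a compression into $M_\eps$: on each join segment in $E_\eps$, multiply the coordinate $1/w-1/\eps$ by $1-t$.

\section{The singular set}\label{sec:singular}

In this section and the next, $G$ is adjoint and $\Q$-simple, and $q\geq2$. Then $\Gamma$ acts faithfully on $D$. Also $d\geq3$, since $d$ is at least the number of positive $\Q$-roots. Put
\[
\Sigma=\{z\in D\mid\Gamma_z\neq1\},\qquad
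\Sigma^\circ=\{z\in\Sigma\mid \dim D^{\Gamma_z}=d\}.
\]

We use a theorem of Berndt and Olmos \cite{BO1}, \cite[Theorem~1.1]{BO2}. In an irreducible symmetric space of non-compact type and rank $r$, every proper totally geodesic submanifold has codimension at least $r$. Codimension $r$ occurs only in the spaces of $\SL_{r+1}(\R)$ and $\SO(r,m)$, $m\geq r$.

\begin{lem}\label{lem:eigen}
Let $2\leq a\leq b$, $g_1\in\OO(a)$ and $g_2\in\OO(b)$. If $\phi\mapsto g_2\phi g_1^{-1}$ is not the identity on $\Hom(\R^a,\R^b)$, then its fixed space has codimension at least $a$. If equality holds and $b\geq3$, then all but one of the $a+b$ eigenvalues of $(g_1,g_2)$ coincide.
\end{lem}

\begin{proof}
The codimension is the number of pairs $(i,j)$ with $\lambda_i\neq\mu_j$, where $\lambda_i$ and $\mu_j$ are the eigenvalues of $g_1$ and $g_2$. If the $\mu_j$ are not all equal, each $i$ contributes at least one pair. Equality then forces each $\lambda_i$ to equal $b-1$ of the $\mu_j$. If the $\mu_j$ are all equal, each $\lambda_i$ that differs from them contributes $b\geq a$ pairs.
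\end{proof}

\begin{lem}\label{lem:fixed}
Let $s\in\Gamma\sm\{1\}$ have finite order. Then $\dim D^s\leq d$. If equality holds, then one of the following occurs.
\begin{enumerate}
\item[(A)] $G=\PGL_{q+1}$ and $s$ is a reflection. Here $D$ is the space of positive forms of determinant $1$, and $D^s$ consists of those for which the two eigenspaces of $s$ are orthogonal.
\item[(B)] $G$ is the special orthogonal group of a rational form of signature $(q,m)$, $m>q$, and Witt index $q$, and $-s$ is the reflection in a negative rational vector $r$. Here $D$ is the space of positive $q$-planes, and $D^s$ is the set $F_r$ of those orthogonal to $r$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $G$ is the restriction of scalars of an absolutely simple group. So each irreducible factor of $D$ has rank at least $q$, and $s$ acts non-trivially on each of them. This gives the inequality. In the case of equality, $D$ is irreducible and the Lie algebra of $G(\R)$ is $\mathfrak{sl}_{q+1}(\R)$ or $\mathfrak{so}(q,m)$.

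In the first case $G$ is split, so $G=\PGL_{q+1}$. Represent $s$ by an orthogonal matrix. Suppose $\R^{q+1}$ is the sum of non-zero invariant subspaces of dimensions $a$ and $b$ with no common eigenvalue. Fixed forms are then block diagonal, so the codimension is at least $ab\geq q$, with equality only for a reflection. Otherwise $q+1=2j$, the fixed forms are the Hermitian forms for a complex structure, and the codimension is $j(j+1)>q$.

In the second case $m\geq3$, and we may exclude $\mathfrak{so}(3,3)=\mathfrak{sl}_4(\R)$. The group $G(\R)$ consists of the proper similitudes modulo scalars. At a fixed point, either $s$ is represented by $(g_1,g_2)\in\OO(q)\times\OO(m)$ of determinant $1$, or $m=q\geq4$ and $s$ interchanges the positive and negative summands.

If $s$ interchanges the summands, it acts on the tangent space, in suitable coordinates, by $x\otimes y\mapsto gy\otimes x$ with $g$ orthogonal. For a complex eigenbasis $e_i$ of $g$, it acts non-trivially on each plane $\langle e_i\otimes e_j,e_j\otimes e_i\rangle$, $i<j$. The codimension is then at least $q(q-1)/2>q$, so this does not occur.

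Thus Lemma~\ref{lem:eigen} applies, and $\pm s$ is a reflection. Since the determinant is $1$, the number $q+m$ is odd and $-s$ is the reflection. Its vector is negative, as otherwise the codimension would be $m>q$. Finally, an adjoint $\Q$-group of type $B$ is the special orthogonal group of a rational form.
\end{proof}

It follows that $\Sigma^\circ$ is a $d$-manifold, open in $\Sigma$, along which the stabilizer is locally constant of order $2$. Moreover $\dim(\Sigma\sm\Sigma^\circ)<d$. Outside cases (A) and (B), $\Sigma^\circ$ is empty.

\begin{prop}\label{prop:connected}
\leavevmode
\begin{enumerate}
\item[(a)] Every component of $\Sigma^\circ$ meets $E$.
\item[(b)] The pair $(D\sm\Sigma,E\sm\Sigma)$ is $(q-1)$-connected.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: both statements in case \textup{(A)}.} We flow away from Ash's retract \cite{A2}; compare \cite[\S7]{PS}. Represent the elements of $\Gamma$ by real matrices of determinant $\pm1$. The stabilizer of a rational line acts on that line by $\pm1$. So there is an invariant set $\mathcal V$ that contains one pair $\pm v\neq0$ from each rational line. It consists of the primitive integral vectors, rescaled by finitely many constants.

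Put $\mu(x)=\min_{v\in\mathcal V}x(v)$, and call the vectors that attain this value minimal. By Mahler's criterion, the families $\{\mu<\delta\}$ and $E_\eps$ are cofinal in each other. Let $\mathcal W$ be the closed set of forms whose minimal vectors span $\R^{q+1}$. It lies in a locally finite union of submanifolds $x(v_0)=\dots=x(v_q)$, with $v_0,\dots,v_q$ a basis. These have codimension $q$.

There is an invariant smooth vector field $\zeta$ on $D\sm\mathcal W$ such that $-x\leq\zeta_x\leq qx$ as quadratic forms, and $\zeta_x(v)=-x(v)$ for every minimal $v$. Near a point whose minimal vectors span $V$, take $-x$ on $V$, plus the multiple of $x$ on the $x$-orthogonal complement that makes the trace zero. The conditions are convex, so these local fields can be averaged over stabilizers and patched.

Along a flow line $x_t$, each $e^tx_t(v)$ is non-decreasing and $e^t\mu(x_t)$ is constant. So no new vector becomes minimal, even in a finite-time limit. As $\zeta$ is bounded, the flow exists for all $t\geq0$. It preserves stabilizers and drives $\mu$ to $0$.

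Given a map of a disc of dimension less than $q$ into $(D\sm\Sigma,E\sm\Sigma)$, slide its boundary along join segments into a set $\{\mu<\delta\}\subset E$. Then move the disc off $\mathcal W$ by general position and apply the flow. This proves (b).

For (a), it suffices to show that $\mathcal W$ contains no open subset of $D^s$ when $s$ is a reflection. Otherwise some basis satisfies $x(v_0)=\dots=x(v_q)$ for all block diagonal forms $x$. The components of the $v_i$ in each eigenspace of $s$ then agree up to sign. So the $v_i$ span at most a plane, contradicting $q\geq2$.

\emph{Step 2: statement \textup{(a)} in case \textup{(B)}.} Suppose $\gamma\in\Gamma$ fixes $\Pi\in F_r$ and fixes a hyperplane of
\[
T_\Pi F_r=\Hom(\Pi,\Pi^\perp\cap r^\perp)
\]
pointwise. Since $q\geq2$, the images of the maps in this hyperplane span $\Pi^\perp\cap r^\perp$. So $\gamma$ preserves that space, and Lemma~\ref{lem:eigen} shows that $\gamma$ fixes $F_r$ pointwise. Hence $F_r\sm\Sigma^\circ$ has codimension at least $2$ in $F_r$, and $F_r\cap\Sigma^\circ$ is connected and dense in $F_r$.

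The Witt index is at least $2$, so $r^\perp$ contains a non-zero integral isotropic vector. Its length for the majorant of $\Pi$ becomes arbitrarily small as $\Pi$ varies in $F_r$. On $M$ such lengths are bounded below. So $F_r$ meets $E$.

\emph{Step 3: statement \textup{(b)} when $\Sigma$ has codimension at least $3$.} By general position, $D\sm\Sigma$ is simply connected and $E\sm\Sigma$ is connected. This settles $q=2$. If $q\geq3$, then $E\sm\Sigma$ is also simply connected, and by the Hurewicz theorem it is enough to compute homology.

By (a), the map $H^d_c(\Sigma^\circ\cap E)\to H^d_c(\Sigma^\circ)$ is onto, so $H^d_c(\Sigma^\circ\cap M)=0$. Put $C=\Sigma\cap M$. As $\dim(\Sigma\sm\Sigma^\circ)<d$, we get $H^j_c(C)=0$ for $j\geq d$. Alexander duality gives $H_j(D,D\sm C)=0$ for $j\leq q$. Since $D\sm C=(D\sm\Sigma)\cup E$, excision gives an exact sequence
\[
H_{j+1}(D,D\sm C)\longrightarrow H_j(D\sm\Sigma,E\sm\Sigma)\longrightarrow H_j(D,E).
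\]
Both outer terms vanish for $j\leq q-1$.

\emph{Step 4: statement \textup{(b)} in case \textup{(B)} with $q=2$.} This is the only remaining case. Let $\Sigma_2$ be the union of the fixed sets $F_r$ of codimension $2$. The rest of $\Sigma$ can be avoided by general position, so we ignore it.

Choose integral vectors $e_1,e_2$ that span a totally isotropic plane. Each positive plane has a unique basis $x=(x_1,x_2)$ with $(x_i,e_j)=\delta_{ij}$. This identifies $D$ with the set of such pairs whose Gram matrix $\Theta(x)$ is positive definite. A symmetric matrix $\xi\in\Sym_2(\R)$ acts on pairs by
\[
(x+\xi)_i=x_i+\tfrac12\sum_j\xi_{ij}e_j,\qquad\text{so that}\qquad\Theta(x+\xi)=\Theta(x)+\xi.
\]
The majorant at $x$ has Gram matrix $2\Theta(x)^{-1}$ on $e_1,e_2$. By Minkowski's theorem, $U=\{\det\Theta>R\}$ lies in $E$ for large $R$.

Put $\rho_j=(e_j,r)$. The equations of $F_r$ on the orbit of $x$ are $(\xi\rho)_i=-2(x_i,r)$. If $x\notin F_r$, they have no solution for $\rho=0$. For $\rho\neq0$ they define a line whose direction is a positive semidefinite matrix of rank one. Distinct $F_r$ meet in codimension $4$, if at all, and the orbits have dimension $3$. So for almost all $x$ these lines are pairwise disjoint in $D$. Call such an $x$ generic.

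Since $E\sm\Sigma$ is connected, it suffices to deform a path $\alpha$ in $D\sm\Sigma_2$ with ends in $U$ into $U$, keeping its ends fixed. Let $\Omega$ be the set of positive semidefinite $\xi$ of trace at most $\tau$, and let $\Omega^+$ be the part of trace $\tau$. Take $\tau$ so large that $\alpha(t)+\Omega^+\subset U$ for all $t$.

For each $t$, the compact set $\alpha(t)+\Omega$ meets only finitely many of the lines. So some segment $\alpha(t)+[0,1]\xi$, $\xi\in\Omega^+$, misses $\Sigma_2$, and the same $\xi$ works for nearby $t$. Subdivide $\alpha$ accordingly, perturb it so that the interior division points are generic, and push each piece into $U$ by its $\xi$. The two segments created at the ends of $\alpha$ lie in $U$.

At each interior division point $x$ there remains a path in $(x+\Omega)\sm\Sigma_2$ with ends in $x+\Omega^+$. The lines are disjoint there. A partition of unity therefore gives a vector field near $x+\Omega$ in the orbit that is tangent to the lines and whose values are positive semidefinite of trace one. Its flow, stopped at trace $\tau$, moves the path into $x+\Omega^+$ without meeting $\Sigma_2$.
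\end{proof}

\section{Compressions}\label{sec:compress}

\subsection{Geometric lemmas}
The next two lemmas are standard in PL topology. We give the formulas to show that the maps are tame.

\begin{lem}\label{lem:collapse}
Let $R\supset R'$ be closed subpolyhedra of a PL manifold without boundary. Suppose that $R$ collapses to $R'$ in finitely many steps. Then there is a pseudo-isotopy $g$ with $g_1(R)=R'$ that fixes $R'$ and is supported in any given neighborhood of the closure of $R\sm R'$.
\end{lem}

\begin{proof}
It is enough to treat the collapse of a simplex $\sigma=\tau*v$ from its free face $\tau$. Identify the link of $\tau$ with a suspension $\{v,v'\}*L$. The star of $\tau$ is then the join of $\partial\tau*L$ with the arc $v'\hat\tau v$, where $\hat\tau$ is the barycenter. Move $\hat\tau$ linearly to $v$ along this arc, and take the join with the identity. This fixes the complement of the open star, which contains $R'$, and carries $\sigma$ onto $\partial\tau*v$. Shrinking $v'$ and $L$ toward $\hat\tau$ makes the support as close to $\sigma$ as we like.
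\end{proof}

A compactly supported pseudo-isotopy of the manifold $\Gamma\backslash(D\sm\Sigma)$ lifts to one of $D$. So the lemma applies equivariantly to collapses that take place away from $\Sigma$.

\begin{lem}\label{lem:crush}
Let $Y\subset D$ be a full invariant subcomplex of $\Db$. Let $A$ be an invariant polyhedral neighborhood of $Y$ of the form $\{1-u_Y\leq\rho\}$, where $\rho$ is a tame function of the join segment with values in a compact subset of $(0,1)$. Let $p:A\to Y$ be the projection along join segments. There is a pseudo-isotopy $g$ such that $g_1|_A=p$ and $g_1$ maps $D\sm A$ homeomorphically onto $D\sm Y$. For every cocompact polyhedron $R\supset A$, the map $g_1:R\to g_1(R)$ is a $\Gamma$-homotopy equivalence.
\end{lem}

\begin{proof}
In the coordinate $s=1-u_Y$ on each join segment, put
\[
g_t(s)=(1-t)s+t\max\Bigl(0,\frac{s-\rho}{1-\rho}\Bigr).
\]
Then $g_1(R)$ is the adjunction space $R\cup_pY$, and $p$ is a $\Gamma$-homotopy equivalence.
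\end{proof}

\subsection{A first spine}

\begin{thm}\label{thm:first}
There is a spine $Z$ that admits a compression and satisfies $\dim(Z\cap\Sigma)<d$.
\end{thm}

\begin{proof}
\emph{Step 1: a forest in $\Sigma^\circ$.} Take a triangulation $K$ of $\Db$ in which $\partial\Db$ and the closure $\overline\Sigma$ are full subcomplexes. Let $K'$ be its barycentric subdivision. Form the graph whose vertices are the $d$-simplices of $\overline\Sigma$ and whose edges are the $(d-1)$-simplices with interior in $\Sigma^\circ$. Call a $d$-simplex a \emph{root} if it meets $\partial\Db$. By Proposition~\ref{prop:connected}(a), each component of the graph contains a root.

In the finite quotient graph, choose a spanning forest with exactly one root in each tree. Stabilizers are locally constant on $\Sigma^\circ$, so these trees lift to finite trees, which we realize in $K'$. To the tree with root $\sigma$ add the cone from $\hat\sigma$ over the face $\sigma\cap\partial\Db$. Let $L$ be the union of $\partial\Db$ with these trees and cones. A $(d-1)$-simplex used as an edge of a tree does not meet $\partial\Db$, so $L$ is full in $K'$. Put $O=\Db\sm L$. If $\Sigma^\circ$ is empty, then $O=D$.

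\emph{Claim. For every $\eps$ and every cocompact $C\subset O$, there is an isotopy $\varphi$ of $D$ that fixes $C$ and has $\varphi_1(M_\eps)\subset O$.}

Let $T$ be a component of $L\cap D$, with stabilizer $\{1,s\}$, and put $F=D^s$. For small $\delta<\eps$, the set $T$ collapses to $T\cap\{w\leq\delta\}$. Apply Lemma~\ref{lem:collapse} in $F$, stop just before time $1$, and invert. This gives an isotopy $\varphi^F$ of $F$, with compact support close to $T$, that moves $F\cap M_\eps$ off $T$.

Near this support, $D$ has a tame tubular neighborhood $F\times\R^q$ on which $s(x,y)=(x,-y)$. Extend the isotopy by
\[
(x,y)\longmapsto\bigl(\varphi^F_{t\chi(|y|)}(x),y\bigr),
\]
where $\chi$ is a PL cutoff function with $\chi(0)=1$ and small support. The extension commutes with $s$ and moves $M_\eps$ off $T$. Do this for one component in each orbit and translate by $\Gamma$. The supports can be kept disjoint from each other, from the other components, and from $C$. This proves the claim.

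By the claim, every compact subset of $O$ lies in a $\Gamma$-contractible subset $\varphi_1(M_\eps)$ of $O$. Hence $O$ is $\Gamma$-contractible.

\emph{Step 2: the free part.} Let $J$ be the full subcomplex of $K'$ on the vertices not in $L$. Put $u=u_J$ and $u'=u_{\overline\Sigma}$, both taken in $K'$. Then $O=\{u>0\}$, so the manifold $V=\{u\geq1/2\}$ is $\Gamma$-contractible. There is a compression into $V$: compress into $M_\eps$, apply the claim, and slide along the join segments of $J$.

The complex $Y=J\cap\overline\Sigma$ has dimension less than $d$, because the barycenters of all $d$-simplices of $\overline\Sigma$ lie in $L$. Put
\[
N=V\cap\{u'\geq3/4\},\qquad \widetilde W=V\cap\{u'\leq3/4\}.
\]
The function $u'$ is affine on the convex cells of $V$, with values $0$, $1/2$ or $1$ at their vertices. So $N$ is a regular neighborhood of $\Sigma\cap V$ in $V$ that meets $\partial V$ regularly. Thus $W=\Gamma\backslash\widetilde W$ is a compact manifold, with $\partial_0W$ given by $u=1/2$ and $\partial_1W$ by $u'=3/4$. Moreover
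\[
(\widetilde W,\partial_0\widetilde W)\simeq(V\sm\Sigma,\partial V\sm\Sigma)\simeq\bigl(O\sm\Sigma,\;O\sm(J\cup\Sigma)\bigr).
\]

These spaces $\widetilde W$ and $O\sm\Sigma$ are connected, and we show that the last pair is $(q-1)$-connected. By the claim there is a set $M'=\varphi_1(M_\eps)$ with $V\subset M'\subset O$. By Proposition~\ref{prop:connected}(b), the pair $(M'\sm\Sigma,\partial M'\sm\Sigma)$ is $(q-1)$-connected. Given a relative disc of dimension less than $q$, slide its boundary out of $M'$ along the join segments of $J$. The disc can then be deformed, inside $O\sm\Sigma$ and relative to its boundary, off the interior of $M'$. It then misses $J$.

\emph{Step 3: the spine.} Since $d\geq3$, Theorem~\ref{thm:wall} applies with $r=q-1$. So $V$ collapses, away from $\Sigma$, to $N\cup R$, where $R\subset\widetilde W$ is an invariant polyhedron of dimension at most $d$. The set $N\cup R$ is $\Gamma$-contractible, and it admits a compression by Lemma~\ref{lem:collapse}.

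The functions $u$ and $u'$ are affine along the join segments of $Y$, and $u_Y\geq u+u'-1\geq1/4$ on $N$. So Lemma~\ref{lem:crush} applies with $A=N$. Put $Z=g_1(N\cup R)=Y\cup g_1(R)$. This is a spine with a compression. Outside $N$ the map $g_1$ preserves stabilizers, so $Z\cap\Sigma=Y$.
\end{proof}

\section{Minimal spines}\label{sec:minimal}

We now drop the restrictions on $G$.

\begin{thm}\label{thm:taut}
Every arithmetic group has a taut spine that admits a compression.
\end{thm}

\begin{proof}
The adjoint group of $G$ is a product of $\Q$-simple groups $G_i$. The image of $\Gamma$ has finite index in the product of its projections $\Gamma_i$, which are arithmetic. Products of spines and of compressions for the $\Gamma_i$ are spines and compressions for $\Gamma$. The Tits building is the join of those of the $G_i$, and its apartments are the joins of apartments. So the K\"unneth formula shows that a product of taut spines is taut. We may therefore assume that $G$ is adjoint and $\Q$-simple. If $q=0$, take $Z=D$.

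\emph{Step 1: rank one.} Let $q=1$. We recall the construction of \cite[\S\S3--6]{Y}. Choose an invariant family of exhaustion functions $f_P$, $P\in\Par$. Let $D(P)$ be the set where $f_P$ is largest, and let $D'(P)$ be the open set where it is strictly largest. The spine $D_0$ is the complement of the sets $D'(P)$.

Write $s\circ z$ for the geodesic action of $P$, normalized to multiply $f_P$ by $s$. Each point of $D(P)$ is uniquely $s\circ z$ with $z\in D(P)\cap D_0$ and $s\geq1$, and it lies in $D'(P)$ exactly when $s>1$. Yasaki's deformation retraction is
\[
h_t(s\circ z)=\bigl((1-t)s+t\bigr)\circ z.
\]
It is bijective for $t<1$, hence a homeomorphism by invariance of domain.

Each $f_P$ is a constant times a negative rational power of the norm of a vector in a rational representation. These vectors lie in finitely many $\Gamma$-orbits. So the $f_P$ are semi-algebraic, and locally only finitely many of them attain the maximum. Thus $D_0$ is tame and $h$ is a compression.

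Every point of $D_0$ is in the closure of at least two of the sets $D'(P)$. So $D_0$ separates every small ball about that point, and therefore has local dimension $n-1$ there. The two sides of an $(n-1)$-simplex of $D_0$ lie in distinct sets $D'(P)$ and $D'(Q)$. The simplex is dual to an arc that joins the boundary components of $P$ and $Q$, so its class is $\pm(P-Q)$. This is an apartment class.

\emph{Step 2: correcting the classes.} Let $q\geq2$, and triangulate $\Db$ with the spine $Z$ of Theorem~\ref{thm:first} as a subcomplex. The $d$-simplices of $Z$ form finitely many free orbits, and their classes generate $\St$. Hence $\St$ is generated over $\Z\Gamma$ by finitely many apartment classes $a_1,\dots,a_l$. Subdivision produces repeated classes. So we may assume that the orbits of $d$-simplices are represented by $e_1,\dots,e_m,f_1,\dots,f_l$, where the classes of the $e_i$ alone generate $\St$ over $\Z\Gamma$.

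Let $Y$ be the $(d-1)$-skeleton of $Z$. It is full in the barycentric subdivision $K'$. Put $A=\{u_Y\geq1/2\}$. A regular neighborhood $V$ of $Z$ is obtained from $A$ by attaching disjoint $d$-handles, one for each $d$-simplex. These handles miss $\Sigma$. The set $V$ is $\Gamma$-contractible and admits a compression. Each handle has a class, the image of its generator under $H^d_c(V,A)\to H^d_c(V)=\St$. This is the class of its simplex.

Both $A$ and its complement are connected, and $D$ is contractible. So $\partial A$ is connected. The set $\Sigma$ meets the bicollar of $\partial A$ in a product, so $\Sigma\cap\partial A$ has codimension at least $2$ in $\partial A$. The attaching spheres have codimension $q\geq2$. Hence $\partial A$ remains connected when $\Sigma$ and the attaching spheres are removed.

Let $e$ and $f$ be handles in different orbits, and let $\gamma\in\Gamma$. By the last paragraph, we can slide $f$ over $e$ in the manifold $\Gamma\backslash(D\sm\Sigma)$, along a band that lifts to one from $f$ to $\gamma^{-1}e$ \cite[Ch.~6]{RS}. This replaces $f$ by $f\pm\gamma^{-1}e$ in the basis of $H_d(V,A)$, with either sign. Passing to the dual basis, its effect on classes is
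\begin{equation}\label{eq:slide}
c(e)\longmapsto c(e)\pm\gamma\,c(f),
\end{equation}
with either sign, and the classes of the other orbits are unchanged. The new set $V$ is the image of the old one under an isotopy of $D$, and it again consists of $A$ and disjoint $d$-handles.

Use \eqref{eq:slide} repeatedly, first to make $c(f_j)=a_j$ for all $j$, and then to make $c(e_i)=a_1$ for all $i$. Every handle now has an apartment class.

\emph{Step 3: covering the lower skeleton.} Choose a simplex $\sigma$ in each orbit of maximal simplices of $Y$ in $K'$, and an $n$-simplex $\sigma*\beta$ of $K'$. The face $\beta$ misses $Y$, and its interior points have trivial stabilizer, because one of its vertices is the barycenter of an $n$-simplex. Choose an interior point $y_\sigma$ of $\beta$, with the points $y_\sigma$ in distinct orbits. Put
\[
\sigma'=\{\tfrac12x+\tfrac12y_\sigma\mid x\in\sigma\}\subset\partial A\sm\Sigma.
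\]
The simplices $\sigma'$ and their translates are pairwise disjoint, and the projection $p:A\to Y$ maps $\sigma'$ onto $\sigma$.

The attaching sphere of $f_1$ has dimension $d-1$, so it contains disjoint simplices of the same dimensions as the $\sigma'$. Both families consist of faces of disjoint top-dimensional simplices in the connected manifold $\Gamma\backslash(\partial A\sm\Sigma)$. By the disc theorem \cite[Ch.~3]{RS}, a compactly supported isotopy carries the first family to the second. Extend it over the bicollar to an isotopy of $D$ that preserves $A$, and move all the handles by it. Their classes do not change, and now $p$ maps the union of the attaching spheres onto $Y$.

Let $R$ be the union of $A$ and the cores of the handles. Then $V$ collapses to $R$ away from $\Sigma$. So $R$ is $\Gamma$-contractible, and it admits a compression by Lemma~\ref{lem:collapse}. By Lemma~\ref{lem:crush}, $g_1(R)$ is a spine with a compression. It is the union of $Y$ and one open $d$-cell for each handle. Each cell has the class of its handle, and the closures of the cells cover $Y$. So $g_1(R)$ is taut.
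\end{proof}

\begin{thm}\label{thm:space}
With the Hausdorff metric, the spaces of spines, of minimal spines, and of taut spines for $\Gamma$ are contractible.
\end{thm}

\begin{proof}
Let $Z_*$ be a taut spine with compression $h$, and consider $(Z,t)\mapsto h_t(Z)$. For $t<1$, the map $h_t$ is a tame equivariant homeomorphism isotopic to the identity, so it preserves each of the three spaces. Since $Z_*$ is minimal, $h_1(Z)=Z_*$ for every spine $Z$. The spines within distance $1$ of a given one lie in a cocompact set $C$, and $h$ is uniformly continuous on $C\times[0,1]$. So the homotopy is continuous.
\end{proof}

\section{The family of spines}\label{sec:family}

We return to the number field $k$ and the building $B$. For one vertex $v$ in each $G(k)$-orbit, choose a taut spine $Z_v$ for $\Gamma_v$ and a compression $h^v$ into it. For $g\in G(k)$ put
\[
Z_{gv}=gZ_v,\qquad h^{gv}_t=g\,h^v_t\,g^{-1}.
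\]
This is well defined because the choices are $\Gamma_v$-equivariant.

\begin{defn}\label{defn:family}
Let $\sigma$ be a simplex of $B$ with vertices $v_0<\dots<v_m$, and let $b=\sum b_iv_i\in\sigma$. Put $t_i=b_i/\max_jb_j$ and
\[
\Phi_b=h^{v_0}_{t_0}\circ\dots\circ h^{v_m}_{t_m},\qquad Z_b=\Phi_b(D).
\]
Let $\ZZ=\bigcup_bZ_b\times\{b\}\subset D\times B$, and write $\ZZ_A$ for the part over a subset $A\subset B$.
\end{defn}

A vertex with $b_i=0$ contributes the identity. So $\Phi_b$ does not depend on $\sigma$, and $Z_{gb}=gZ_b$ for all $g\in G(k)$.

\begin{prop}\label{prop:family}
Each $Z_b$ is a taut spine for the stabilizer of $b$, and $b\mapsto Z_b$ is continuous in the Hausdorff metric. For each closed simplex $\sigma$, the set $\ZZ_\sigma$ is tame, $\Gamma_\sigma$-cocompact, $\Gamma_\sigma$-contractible, and of dimension $d+\dim\sigma$.
\end{prop}

\begin{proof}
The convex cells $\tau_i=\{b\in\sigma\mid t_i=1\}$ cover $\sigma$. Put
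\[
\psi^i_b=h^{v_0}_{t_0}\circ\dots\circ h^{v_{i-1}}_{t_{i-1}},
\]
and fix a spine $C$ for $\Gamma_\sigma$. For $b\in\tau_i$, the remaining factors of $\Phi_b$ give a $\Gamma_\sigma$-map $D\to Z_{v_i}$. Its restriction to $C$ is onto, because $Z_{v_i}$ is minimal. Hence
\begin{equation}\label{eq:slice}
Z_b=\Phi_b(C)=\psi^i_b(Z_{v_i})\qquad(b\in\tau_i).
\end{equation}

The first equality shows that $\ZZ_\sigma$ is the image of $C\times\sigma$ under a tame equivariant map. This gives tameness, cocompactness and continuity.

If $i$ is the least index with $b\in\tau_i$, then $\psi^i_b$ is a tame homeomorphism that is $\Gamma_\sigma$-equivariantly isotopic to the identity. Taking $b$ in the interior of $\sigma$, we see that $Z_b$ is a taut spine for the stabilizer of $b$. This also gives the dimension of $\ZZ_\sigma$.

Put $\sigma_i=\tau_0\cup\dots\cup\tau_i$. By \eqref{eq:slice}, the proper map
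\begin{equation}\label{eq:attach}
Z_{v_i}\times\tau_i\longrightarrow\ZZ_{\tau_i},\qquad(z,b)\longmapsto(\psi^i_b(z),b),
\end{equation}
is onto, and it is bijective over $\tau_i\sm\sigma_{i-1}$. So for $i\geq1$, the space $\ZZ_{\sigma_i}$ is obtained from $\ZZ_{\sigma_{i-1}}$ by attaching $Z_{v_i}\times\tau_i$ along $Z_{v_i}\times(\tau_i\cap\sigma_{i-1})$.

The polyhedron $\tau_i\cap\sigma_{i-1}$ is star-shaped about the barycenter of $\sigma$, so it is a strong deformation retract of $\tau_i$. Thus $\ZZ_{\sigma_i}$ equivariantly deformation retracts to $\ZZ_{\sigma_{i-1}}$. Since $\ZZ_{\sigma_0}=Z_{v_0}\times\tau_0$ is $\Gamma_\sigma$-contractible, so is $\ZZ_\sigma$.
\end{proof}

\begin{thm}\label{thm:retraction}
There is a $G(k)$-equivariant strong deformation retraction of $D\times B$ onto $\ZZ$ that preserves $D\times\sigma$ for every closed simplex $\sigma$.
\end{thm}

\begin{proof}
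We construct, by induction on $m=\dim\sigma$, a $\Gamma_\sigma$-equivariant strong deformation retraction of $D\times\sigma$ onto $\ZZ_\sigma\cup(D\times\partial\sigma)$. The retractions for the proper faces deform the latter set onto $\ZZ_\sigma$. So it is $\Gamma_\sigma$-contractible by Proposition~\ref{prop:family}, and the required retraction exists by Section~\ref{sec:tame}. Choose it for one simplex in each orbit and translate by $G(k)$.

Now perform the retractions for the $m$-simplices during the interval $[2^{-m-1},2^{-m}]$, keeping $\ZZ$ fixed. Only finitely many stages affect a given $D\times\sigma$. The result is continuous because $B$ has the weak topology and $D\times[0,1]$ is locally compact.
\end{proof}

\begin{proof}[Proof of the Main Result]
Identify $B_S$ with a $\Gamma$-invariant subcomplex of $B$, as in Section~\ref{sec:building}, and put $X_0=\ZZ_{B_S}$. Theorem~\ref{thm:retraction} gives the retraction. Proposition~\ref{prop:family} and \eqref{eq:vcd} give (1) and (3). Theorem~\ref{thm:space} gives the last assertion.

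For (2) we apply Proposition~\ref{prop:criterion}. Put $\nu=\dim B_S$, and let $\pi:X_0\to B_S$ be the projection. The closed inclusion $X_0\subset\Db\times B_S$ is a proper homotopy equivalence on each fiber. So $R^j\pi_!\Z$ is the constant sheaf $\St$ for $j=d$, and it is zero otherwise. The Leray spectral sequence gives
\[
H^{d+\nu}_c(X_0)=H^\nu_c(B_S;\St).
\]

Let $U\subset X_0$ be open and non-empty. The building $B_S$ is the union of its $\nu$-simplices $\sigma$, and $\ZZ_\sigma$ is the image of $C\times\sigma$. So $U$ meets the part of $X_0$ over the interior of some $\nu$-dimensional cell $\tau_i$. There \eqref{eq:attach} trivializes $\pi$. Hence $U$ contains a product $U_1\times U_2$, where $U_1\subset Z_{v_i}$ is an open $d$-cell with apartment class $a$ and $U_2$ is an open $\nu$-cell.

By naturality of the spectral sequence, the class of this product is $\pm[U_2]\otimes a$. Its restriction to an apartment $\R^\nu\subset B_S$ that contains $U_2$ is $\pm a\in H^\nu_c(\R^\nu;\St)=\St$. This is non-zero, which proves (2).

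For (4), let $X'(\I)$ be the set of $(z,b)\in X_0$ such that $z$ has label $\I$ in the taut spine $Z_b$. Equivariance and density follow from Definition~\ref{defn:taut}. Over $\tau_i\sm\sigma_{i-1}$, the map \eqref{eq:attach} preserves labels. The labels of $Z_{v_i}$ are constant on open simplices, and \eqref{eq:attach} is tame and proper. So the decomposition is locally finite and its pieces are tame.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{The group $\SL_2(\Z[1/p])$}
Here $X$ is the product of the upper half-plane and a $(p+1)$-regular tree, and $X_0$ has dimension $2$. Over each vertex of the Bruhat--Tits tree lies a translate of the classical trivalent tree. Every slice is a tree without leaves, and each of its edges is labeled by the two cusps that it separates.

\subsection{Symplectic groups}
For $\Sp_{2g}$ over $\Q$ we have $n=g(g+1)$ and $q=g$. If $N$ has $j$ distinct prime factors, then $\Sp_{2g}(\Z[1/N])$ has a minimal spine of dimension $g^2+jg$. A generic point is labeled by the $2^gg!$ Borel subgroups that contain a split maximal torus. These spines are not defined by shortest vectors, so they do not conflict with the obstruction found by Lacoste \cite{L2}.

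\subsection{Hecke correspondences}
Let $v$ be a vertex of $B$, let $g\in G(k)$, and put $\Lambda=\Gamma_v\cap g\Gamma_vg^{-1}$. The fixed set of $\Lambda$ in $B$ is a connected subcomplex, so it contains an embedded edge path $J$ from $v$ to $gv$. Then $\ZZ_J$ is a cocompact $\Lambda$-equivariant deformation retract of $D\times J$. Its slices are minimal spines that move continuously from $Z_v$ to $gZ_v$. This is an analogue, for every semisimple group, of the well-tempered complex of \cite{McM}.

\end{document}
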